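\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\hthree}{{\mathbb H}^3}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bdry}{\partial}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\nopagebreak[4]}
\newcommand{\done}{\nopagebreak[4]\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Geometric inflexibility and degenerate subgroups of complex Lie groups}
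\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the local deformation theory of Ahlfors, Bers and Sullivan from
$\PSL_2(\cx)$ to every complex simple Lie group $G$. Let $\Gamma$ be a
finitely generated Kleinian group without parabolics, placed in $G$ by the
principal embedding. The deformations of $\Gamma$ that are uniformly small on
its convex core form a complex manifold of dimension
$\frac12|\chi(\Omega/\Gamma)|\dim G$. They are discrete and faithful, they are
limits of Anosov representations, and when $\Omega\neq\emptyset$ most of them
are Zariski dense. In particular, every ending lamination is realized by a
Zariski dense singly degenerate surface group in $G$, while doubly degenerate
groups are rigid. No lower bound on the injectivity radius is assumed.
\end{abstract}

\section{Introduction}

A finitely generated Kleinian group can be quasiconformally deformed only
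through its conformal boundary. By theorems of Ahlfors, Bers and Sullivan
\cite{Bers,Sul}, each geometrically finite end contributes a Teichm\"uller
space of deformations and each degenerate end contributes nothing. The
inflexibility theorems of McMullen \cite{Mc} and of Brock and Bromberg
\cite{BB} make this quantitative: the effect of a deformation fades
exponentially as one moves into the convex core.

Convex cocompact groups have a well developed analogue in Lie groups of higher
rank, the Anosov representations of Labourie and Guichard--Wienhard
\cite{Lab,GW}. Much less is understood about the analogue of the degenerate
groups, which fill out the boundary of quasi-Fuchsian space and from which the
hyperbolic structure on a fibered 3-manifold is built. One can place a
degenerate Kleinian group in a larger group $G$, but it then lies in a copy of
$\PSL_2(\cx)$. It is not structurally stable, so an arbitrarily small
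perturbation may destroy its discreteness. We show that degenerate groups
nevertheless occur as Zariski dense subgroups of every complex simple group,
and in families of the expected dimension.

Throughout, $G$ is a connected complex simple Lie group with trivial center,
$G/K$ is its symmetric space, $G/B$ is its flag variety, and
$\iota\colon\PSL_2(\cx)\to G$ is the principal embedding. For
$G=\PSL_n(\cx)$ this is the irreducible representation.

\begin{theorem}{\sc (Degenerate Surface Groups)}\label{surface}
Let $S$ be a closed orientable surface of genus $g\ge2$. Let
$\Gamma\cong\pi_1(S)$ be any singly degenerate Kleinian group without
parabolics, and let $\lambda$ be its ending lamination. Then $\iota|_\Gamma$
lies in a connected complex submanifold $\cW$ of the $G$-character variety of
$S$, of dimension $(g-1)\dim G$, such that for every $\rho\in\cW$:
\begin{enumerate}
\item $\rho$ is discrete and faithful, and every non-trivial element has
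loxodromic image;
\item there are simple closed curves converging to $\lambda$ whose images have
bounded translation length in $G/K$;
\item there is a continuous equivariant map $\bdry\pi_1(S)\to G/B$ that
identifies exactly the endpoints of leaves and of complementary regions of
$\lambda$;
\item $\rho$ is a limit of Borel Anosov representations.
\end{enumerate}
Outside a proper analytic subset of $\cW$, the image of $\rho$ is Zariski
dense in $G$.
\end{theorem}

Every minimal filling lamination is the ending lamination of such a $\Gamma$.
When $G=\PSL_2(\cx)$ the manifold $\cW$ has dimension $3g-3$ and is obtained
by varying the conformal boundary.

\head{Deformation spaces.} Theorem~\ref{surface} is a case of a result about
Kleinian groups of any topological type. Kleinian groups are assumed to be
torsion-free and non-elementary. Let $M=\hthree/\Gamma$, and let $N$ be a
smooth convex neighborhood of the convex core of $M$. A representation
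$\rho\colon\Gamma\to G$ is an {\em $\epsilon$-deformation} of $\Gamma$ if it
is the holonomy of a flat connection over $N$ that differs from the connection
of $\iota|_\Gamma$ by at most $\epsilon$ at every point; the norm is specified
in Section~\ref{deformations}. This is the analogue of a deformation by a map
with bi-Lipschitz constant near $1$. If $N$ is compact, all nearby
representations qualify. If $M$ has a degenerate end, the condition is very
restrictive.

\begin{theorem}{\sc (Deformation Spaces)}\label{main}
Let $\Gamma$ be a finitely generated Kleinian group without parabolics, with
domain of discontinuity $\Omega$. There are constants $C,\epsilon_1>0$ and a
holomorphic embedding $c\mapsto[\rho_c]$ of a ball about $0$ in $\cx^n$ into
the $G$-character variety of $\Gamma$, where
$$n=\tfrac12\,|\chi(\Omega/\Gamma)|\,\dim G,$$
such that $\rho_0=\iota|_\Gamma$ and the following hold.
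\begin{enumerate}
\item Each $\rho_c$ is a $C|c|$-deformation. It is discrete and faithful, and
the limit set of $\Gamma$ embeds $\rho_c$-equivariantly in $G/B$.
\item Every $\epsilon$-deformation with $\epsilon\le\epsilon_1$ is conjugate
to some $\rho_c$ with $|c|\le C\epsilon$.
\item If $\Omega\ne\emptyset$, then $\rho_c$ has Zariski dense image for all
$c$ outside a proper analytic subset.
\item Each $\rho_c$ is a limit of Borel Anosov representations.
\end{enumerate}
\end{theorem}

The second main result describes the geometry of these deformations. Write
$\fg=\fs\oplus\fs^\perp$, where $\fs$ is the Lie algebra of
$\iota(\PSL_2(\cx))$, and put $\depth(x)=d(x,\bdry N)$.

\begin{theorem}{\sc (Geometric Inflexibility)}\label{inflex}
There are constants $\epsilon_0,C>0$ depending only on $G$ with the following
property. Let $N$ be a convex submanifold of any complete orientable
hyperbolic 3-manifold $M$. An $\epsilon$-deformation over $N$ with
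$\epsilon\le\epsilon_0$ is given, after a change of gauge, by a connection
form $\eta$ with $|\eta|\le C\epsilon$ whose $\fs^\perp$-component satisfies
$$|\eta^\perp(x)|\le C\epsilon\, e^{-\frac34\depth(x)}\qquad\text{for all }x\in N.$$
If $M$ and $N$ are as in Theorem~\ref{main}, then also
$$\int_N e^{\frac32\depth}\,|\eta|^2<\infty,$$
and if the limit set is the whole sphere then $\eta=0$.
\end{theorem}

Thus a degenerate end of $\rho_c$ is exponentially asymptotic to the original
hyperbolic end, even when $\rho_c$ is Zariski dense. The first estimate does
not involve the topology of $M$, and it remains valid in the thin part.

\head{Convergence results.} Because $\epsilon_0$ depends only on $G$,
Theorem~\ref{inflex} can be applied along sequences. Let $Q(X,Y)$ be the
quasi-Fuchsian manifold with conformal boundary $X\sqcup Y$.

\begin{theorem}{\sc (Pseudo-Anosov Double Limits)}\label{double}
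Let $\psi$ be a pseudo-Anosov mapping class of a closed surface, and let
$\rho_\psi$ be the holonomy of the fiber group of its mapping torus. If
$\rho_j\colon\pi_1(S)\to G$ is any $\epsilon_0$-deformation of
$Q(\psi^{-j}X,\psi^jY)$, then $[\rho_j]$ converges to $[\iota\circ\rho_\psi]$.
\end{theorem}

\head{Earlier work.} The basic estimate is the Weitzenb\"ock formula of
Matsushima and Murakami \cite{MM}. It underlies the vanishing theorem of
Raghunathan \cite{Rag} and the harmonic deformation theory of Hodgson and
Kerckhoff \cite{HK}. The idea of combining its boundary term with tameness to
force exponential decay is due to Brock and Bromberg \cite{BB}, who apply it to
quasiconformal deformations that are already known to exist. In higher rank
there is no measurable Riemann mapping theorem to supply the deformations, and
the main task is to construct them.

Menal-Ferrer and Porti \cite{MP} computed the ordinary cohomology of hyperbolic
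3-manifolds with the coefficients used here. That cohomology governs all nearby
representations, discrete or not. Kapovich \cite{Kap} used a vanishing theorem
to show that $\rho_\psi$ is a hyperbolic fixed point of $\psi$, and for limits
of pseudo-Anosov iteration $\cW$ can be thought of as a piece of a stable
manifold. For a general end there is no periodicity to exploit, and there may
be arbitrarily short geodesics. We treat the rotationally symmetric
deformations of Margulis tubes separately, as is done in analytic approaches
to Dehn filling; see \cite{HJ}.

Anosov representations into complex groups have been studied from a Kleinian
point of view in \cite{DS,FPV}. Minsky and Wang \cite{MW} have recently
introduced ending currents for general actions of hyperbolic groups. We know of
no earlier construction of Zariski dense surface groups in higher rank with the
properties in Theorem~\ref{surface}.

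Our results are local. They describe the deformations that stay uniformly close
to a Kleinian group, and do not classify all limits of Anosov representations.
We also leave aside groups with parabolics.

\head{Plan of the paper.} Section~\ref{deformations} shows that uniformly small
deformations are discrete. Section~\ref{infinitesimal} contains the linear
theory, and Section~\ref{inflexibility} proves Theorem~\ref{inflex}.
Section~\ref{tubes} obtains uniform bounds inside Margulis tubes. These are
used in Section~\ref{spaces} to construct and classify the deformations.
Section~\ref{limits} treats limits and completes the proofs.

\section{Deformations}\label{deformations}

We identify $\PSL_2(\cx)$ with its image under $\iota$. Let $o\in\hthree$ be
the point fixed by ${\rm PSU}(2)$, and choose the maximal compact subgroup $K$
to contain ${\rm PSU}(2)$. Let $Z={\rm diag}(\frac12,-\frac12)\in\fs$. It
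generates a unit speed translation of $\hthree$ through $o$, and every simple
root of $G$ takes the value $1$ on it. By Kostant \cite{Kos},
\begin{equation}\label{kostant}
\fg=V_{m_1}\oplus\cdots\oplus V_{m_k},\qquad V_m={\rm Sym}^{2m}\cx^2,
\qquad 1=m_1<m_2\le\cdots\le m_k,
\end{equation}
where $V_{m_1}=\fs$ and no exponent $m_i$ occurs more than twice. We give
$\fg$ a $K$-invariant Hermitian norm and take the sum to be orthogonal.

Given $M=\hthree/\Gamma$, let $E=(\hthree\times\fg)/\Gamma$ be the flat adjoint
bundle. Forms with values in $E$ are equivariant $\fg$-valued forms on
$\hthree$. At the point $x=h\cdot o$ we use the norm $|v|_x=|\Ad(h^{-1})v|$.
The flat connection splits as
$$d=D+T,$$
where $D$ is unitary and $T(e)$ is the action of the infinitesimal translation
in the direction $e$. For a unit vector $e$, the operator $T(e)$ is Hermitian
and has eigenvalues $-m,\dots,m$ on $V_m$. H\"older norms are computed with $D$
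on unit balls in the universal cover. We write $\|\omega\|$ for the supremum of
the local $C^{1,1/2}$ norms of $\omega$, and $\|\omega\|_2$ for its $L^2$-norm
in the quotient.

A closed 3-dimensional submanifold $N\subset M$ is {\em convex} if its preimage
$\tilde N\subset\hthree$ is convex. We assume $o\in\tilde N$. An $E$-valued
1-form $\omega$ on $N$ is {\em flat} if
$$d\omega+\tfrac12[\omega,\omega]=0.$$
In that case $\omega=f^{-1}df$ for a unique $f\colon\tilde N\to G$ with
$f(o)=1$, and
$$f(\gamma x)=\rho(\gamma)f(x)\gamma^{-1}$$
for a representation $\rho\colon\Gamma\to G$, the {\em holonomy} of $\omega$.
We call $\rho$, or any conjugate of it, an {\em $\epsilon$-deformation over
$N$} if $\|\omega\|\le\epsilon$. A {\em gauge transformation} is a map
$g\colon\tilde N\to G$ with $g(\gamma x)=\gamma g(x)\gamma^{-1}$. It replaces
$\omega$ by $\omega^g=g^{-1}dg+\Ad(g^{-1})\omega$ and conjugates the holonomy.

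Suppose $\Gamma$ is finitely generated and has no parabolics. A {\em thickened
core} of $M$ is a convex submanifold $N$ with smooth, strictly convex boundary
that lies within bounded distance of the convex core. By the Ahlfors finiteness
theorem, $\bdry N\cong\Omega/\Gamma$ is compact. It is empty exactly when the
limit set $\Lambda$ is the whole sphere. In Theorem~\ref{main} we fix a
thickened core and consider deformations over it.

Let $\mu$ be the Cartan projection of $G$ to its positive Weyl chamber, so that
$|\mu(g)|$ is the distance from $K$ to $gK$ in $G/K$.

\begin{prop}\label{geometry}
There are $\epsilon_0,C>0$ depending only on $G$ such that the holonomy $\rho$
of a flat form with $\|\omega\|\le\epsilon\le\epsilon_0$ on a convex
submanifold satisfies
\begin{equation}\label{cartan}
|\mu(\rho(\gamma))-d(o,\gamma o)Z|\le C\epsilon\, d(o,\gamma o)
\qquad\text{for all }\gamma\in\Gamma.
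\end{equation}
Moreover there is a continuous $\rho$-equivariant map
$\xi\colon\Lambda\to G/B$ taking distinct points to opposite flags.
\end{prop}

\head{Proof.} Let $x(t)=h\exp(tZ)o$ be a geodesic in $\tilde N$, and put
$$A(t)=f(x(t))\,h\exp(tZ),\qquad U(s,t)=A(s)^{-1}A(t).$$
Then $A^{-1}A'=Z+Y(t)$ with $|Y|\le\epsilon$, and
$-\partial_sU=(Z+Y(s))U$.

Let $V$ be a non-trivial irreducible representation of $G$ with a $K$-invariant
norm and highest weight $\varpi$. The Hermitian operator $Z$ has eigenvalue
$\varpi(Z)$ on the highest weight line, and its other eigenvalues are at most
$\varpi(Z)-1$. Describe nearby lines in $V$ by their slopes $p$ over the
highest weight line. Under the equation $u'=(Z+Y)u$, slopes of size at most $1$
satisfy
$$|p|'\le-|p|+C\epsilon,\qquad |p_1-p_2|'\le-(1-C\epsilon)|p_1-p_2|.$$
So for $s\le t$ the map $U(s,t)$ preserves the cone $|p|\le1$ and contracts it
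exponentially in $t-s$. It keeps the highest weight line within $C\epsilon$ of
itself, and it stretches that line by at least
$e^{(\varpi(Z)-C\epsilon)(t-s)}$. No vector is stretched by more than
$e^{(\varpi(Z)+C\epsilon)(t-s)}$. The logarithm of the operator norm of $U$ is
$\varpi(\mu(U))$. Applying this to a basis of dominant weights gives
$|\mu(U(0,t))-tZ|\le C\epsilon t$. For the geodesic from $o$ to $\gamma o$ we
have $A(0)\in K$ and $A(t)\in\rho(\gamma)K$, which proves \eqref{cartan}.

Now take $\varpi$ regular. Then $G/B$ is the orbit in ${\mathbb P}(V)$ of the
highest weight line $b^+$. For a ray $x(t)$ ending at $z\in\Lambda$, define
$$\xi(z)=\lim_{t\to\infty}A(t)b^+=A(0)\lim_{t\to\infty}U(0,t)b^+.$$
The limit exists by the contraction above. It is uniform over rays from $o$, so
$\xi$ is continuous. Two rays ending at $z$ can be parametrized and framed so
that $A_1(t)^{-1}A_2(t)\to1$, and by the same contraction they give the same
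limit. Hence $\xi$ is equivariant. Finally, let $x(t)$ be the geodesic from
$z'$ to $z$. Then $A(0)^{-1}\xi(z)$ and $A(0)^{-1}\xi(z')$ are within
$C\epsilon$ of the attracting and repelling flags of $\exp Z$, so they are
opposite. \done

We take $\epsilon_0$ so small that the closed $C\epsilon_0$-ball about $Z$ lies
in the open Weyl chamber. Then \eqref{cartan} shows that $\rho$ is discrete and
faithful. Applied to the powers of an element $\gamma$ of translation length
$\ell(\gamma)$, it shows that the Jordan projection of $\rho(\gamma)$ is within
$C\epsilon\ell(\gamma)$ of $\ell(\gamma)Z$. So if $\ell(\gamma)>0$ then
$\rho(\gamma)$ is loxodromic, with translation length comparable to
$\ell(\gamma)$.

A representation is {\em Borel Anosov} if and only if every simple root of
$\mu(\rho(\gamma))$ grows at least linearly in the word length of $\gamma$
\cite{KLP,BPS}. We therefore have the following.

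\begin{cor}\label{anosov}
An $\epsilon_0$-deformation of a convex cocompact group is Borel Anosov.
\end{cor}

\section{Infinitesimal inflexibility}\label{infinitesimal}

Let $\delta$ be the formal adjoint of $d$, and let $\cD=d+\delta$. These
operators preserve the splitting \eqref{kostant}. The next proposition is the
Matsushima--Murakami inequality with its boundary term. We include the
computation because the constant matters.

\begin{prop}\label{gap}
Let $\alpha$ be a $C^1$ form of pure degree on a compact region $W\subset M$
with piecewise smooth boundary. Suppose $\alpha$ takes values in the summands
$V_{m_i}$ with $m_i\ge m$. Then
$$m^2\int_W|\alpha|^2\le\int_W|\cD\alpha|^2+C\int_{\bdry W}|\alpha|^2,$$
where $C$ depends only on $G$.
\end{prop}

\head{Proof.} It suffices to treat a single summand $V_m$. Choose an
orthonormal frame $e_i$, and let $\varepsilon_i$ and $\varepsilon_i^*$ be
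exterior and interior multiplication by $e_i$. Then $T=\sum\varepsilon_iJ_i$,
where the $J_i$ are the angular momentum operators of spin $m$. The tensor $T$
is parallel, so
$$T^*D+DT^*=\sum J_iD_{e_i}=-(TD^*+D^*T).$$
It follows that the cross terms in $|(D+T)\alpha|^2+|(D^*+T^*)\alpha|^2$ add up
to the divergence of a vector field bounded by $C|\alpha|^2$. It remains to
bound
$$T^*T+TT^*=\sum_iJ_i^2+\sum_{i,j}\varepsilon_i\varepsilon_j^*[J_i,J_j]
=m(m+1)-\sum_lS_lJ_l$$
from below, where the $S_l$ are the angular momentum operators on forms. In
degrees $0$ and $3$ the last sum vanishes. In degrees $1$ and $2$ the forms have
spin $1$, and by the Clebsch--Gordan rule the sum has eigenvalues $m$, $-1$ and
$-m-1$. In every case $T^*T+TT^*\ge m^2$. \done

The same computation shows that $\delta d=D^*D+m(m+1)$ on sections of $V_m$.

Let $\varphi$ be a Lipschitz function with compact support in the interior of
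the domain of $\alpha$. Since
$|\cD(\varphi\alpha)-\varphi\cD\alpha|=|d\varphi||\alpha|$, the proposition
gives
\begin{equation}\label{agmon}
m\|\varphi\alpha\|_2\le\|\varphi\cD\alpha\|_2+\big\|\,|d\varphi|\,\alpha\big\|_2 .
\end{equation}

\begin{cor}\label{inverse}
On a complete hyperbolic 3-manifold, $\cD$ is invertible on $L^2$. If
$a\ge0$ is a $\frac12$-Lipschitz function, then
$$\|e^a\cD^{-1}\beta\|_2\le2\|e^a\beta\|_2.$$
If $\beta$ is a closed $L^2$ form of degree $p$, then $\cD^{-1}\beta$ has degree
$p-1$ and $d\cD^{-1}\beta=\beta$.
\end{cor}

\head{Proof.} By completeness $\cD$ is essentially self-adjoint. The operator
$\cD^2$ preserves degrees and is at least $1$ by Proposition~\ref{gap}, so
$\cD$ is invertible. For the weighted bound, use \eqref{agmon} with
$\varphi=e^{\min(a,j)}$ and let $j\to\infty$; a bounded $\varphi$ is allowed by
completeness. Finally $\cD^{-2}$ commutes with $d$, so for closed $\beta$ we
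have $\cD^{-1}\beta=\delta\cD^{-2}\beta$ and $d\delta\cD^{-2}\beta=\beta$. \done

Tameness enters through the following lemma, whose proof follows \cite{BB}.

\begin{lemma}\label{bounded}
Let $N$ be a thickened core and let $\alpha$ be a bounded $C^1$ form of pure
degree on $N$. If $|\cD\alpha|\le\frac12|\alpha|+b$ with $b\in L^2(N)$, then
$\alpha\in L^2(N)$ and
\begin{equation}\label{coregap}
\int_N|\alpha|^2\le\int_N|\cD\alpha|^2+C\int_{\bdry N}|\alpha|^2.
\end{equation}
\end{lemma}

\head{Proof.} The manifold $M$ is topologically tame \cite{Ag,CG}, hence
geometrically tame \cite{Can}. So $N$ is exhausted by compact regions $W_j$
whose boundaries have uniformly bounded area. Proposition~\ref{gap} gives
$$\tfrac12\int_{W_j}|\alpha|^2\le2\int_Nb^2+C\sup|\alpha|^2\,{\rm area}(\bdry W_j),$$
so $\alpha$ and $\cD\alpha$ lie in $L^2$. To obtain \eqref{coregap}, apply the
proposition to $\chi_j\alpha$, where the $\chi_j$ are compactly supported
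functions with bounded gradient that equal $1$ on larger and larger sets. \done

Call a convex submanifold $N$ {\em admissible} if $\Gamma$ has no parabolics,
$\Sigma=\bdry N$ is smooth and compact, and the fundamental group of each
component of $\Sigma$ has non-elementary image in $\Gamma$. A thickened core is
admissible. So is its union with any collection of geometrically finite ends.

A non-elementary group is Zariski dense in $\PSL_2(\cx)$, so
$H^0(\Sigma;E)=0$, and $H^2(\Sigma;E)=0$ by duality. Thus $H^1(\Sigma;E)$ has
dimension $|\chi(\Sigma)|\dim G$. The Killing form makes it a symplectic
vector space. Let $L\subset H^1(\Sigma;E)$ be the space of classes that extend
to closed $L^2$ forms on $N$.

\begin{theorem}\label{lagrangian}
Let $N$ be admissible. Then $L$ is Lagrangian. It is the direct sum of
subspaces $L_i$ with coefficients in $V_{m_i}$, of dimension
$\frac12(2m_i+1)|\chi(\Sigma)|$. Each $c\in L$ extends to a closed form
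$$h_c=\sigma_c-\cD^{-1}\beta_c$$
on $N$, where $\sigma_c$ and $\beta_c$ are smooth, linear in $c$, and supported
in a collar of $\Sigma$.
\end{theorem}

\head{Proof.} Let $L'$ be the space of classes that extend to closed $L^2$
forms on the closure of $M\setminus N$. The Killing product of two closed $L^2$
1-forms is a closed integrable 2-form. By Stokes' theorem, applied with the
cutoff functions $\chi_j$, its integral over $\Sigma$ vanishes. Hence $L$ and
$L'$ are isotropic.

Represent a class $c\in H^1(\Sigma;E)$ by a closed form on a collar of $\Sigma$
in $N$. Multiply it by a cutoff function equal to $1$ near $\Sigma$ to obtain a
form $\sigma_c$ on $N$. Then $\beta_c=d\sigma_c$ extends by zero to a closed
form on $M$. Put $\alpha=\cD^{-1}\beta_c$. By Corollary~\ref{inverse}, the form
$h_c=\sigma_c-\alpha$ is closed on $N$, and $\alpha$ is closed outside $N$. So
$$c=[h_c]+[\alpha]\in L+L'.$$
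Two isotropic subspaces that span a symplectic space are complementary
Lagrangians. If $c\in L$ then $[\alpha]\in L\cap L'=0$, so $h_c$ represents
$c$. The argument applies to each $V_{m_i}$ separately, using its invariant
symmetric bilinear form. \done

\section{Inflexibility}\label{inflexibility}

A flat form with $\delta\omega=0$ satisfies
$\cD\omega=-\frac12[\omega,\omega]$. If $\omega$ is small then $\cD\omega$ is
much smaller, and the estimates of Section~\ref{infinitesimal} apply. We first
show that a change of gauge puts us in this situation. Let $\nu$ be the unit
normal to $\bdry N$.

\begin{lemma}\label{gauge}
Let $N$ be either a complete hyperbolic 3-manifold or a thickened core. For
each 1-form $\omega$ on $N$ with $\|\omega\|$ small there is a section $u$ of
$E$, depending holomorphically on $\omega$, such that
$\|u\|_{C^{2,1/2}}\le C\|\omega\|$ and $\hat\omega=\omega^{\exp u}$ satisfies
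$$\delta\hat\omega=0,\qquad\hat\omega(\nu)=0.$$
When $\bdry N=\emptyset$ the constants depend only on $G$.
\end{lemma}

\head{Proof.} By the implicit function theorem it suffices to show that
$$u\mapsto(\delta du,\,du(\nu))$$
is an isomorphism from $C^{2,1/2}(N)$ to
$C^{0,1/2}(N)\times C^{1,1/2}(\bdry N)$. Recall that
$\delta d=D^*D+m(m+1)$ on $V_m$. If $du(\nu)$ is replaced by $D_\nu u$, the map
is an isomorphism by the maximum principle and the Schauder estimates. The
latter are applied in $\hthree$, so the bounds are universal when there is no
boundary.

The difference $u\mapsto T(\nu)u$ is a compact operator, so our map is Fredholm
of index zero. Let $u$ be in its kernel. Lemma~\ref{bounded} shows first that
$du\in L^2$ and then that $u\in L^2$. Integration by parts now gives $du=0$,
and $E$ has no non-zero flat sections. \done

\head{Proof of Theorem~\ref{inflex}.} Let $\omega$ be flat on $N$ with
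$\|\omega\|\le\epsilon$. Choose a function $\chi$ on $M$, supported in $N$ and
with universally bounded derivatives, that equals $1$ where $\depth\ge1$. Apply
Lemma~\ref{gauge} to $\chi\omega$ on $M$, and put $\eta=\omega^{\exp u}$. Then
$\eta$ is flat on $N$ and $\|\eta\|\le C\epsilon$. Where $\depth\ge1$ we have
$\cD\eta=-\frac12[\eta,\eta]$. Since $[\fs,\fs]\subset\fs$, we may choose
$\epsilon_0$ so that in this region
$$|\cD\eta|\le\tfrac18|\eta|\qquad\text{and}\qquad
|\cD\eta^\perp|\le\tfrac18|\eta^\perp|.$$

Let $x\in\tilde N$ and $2\le t\le\depth(x)-1$. Let $r$ be the distance from $x$
in $\hthree$. The form $\eta^\perp$ takes values in summands with $m_i\ge2$.
Apply \eqref{agmon} in $\hthree$ with $m=2$, taking $\varphi$ to be $e^{-7r/4}$
cut off linearly on $t-1\le r\le t$. This gives
$$\Big(2-\frac18-\frac74\Big)\|\varphi\eta^\perp\|_2
\le C\epsilon\,e^{-7t/4}\,{\rm vol}(B(x,t))^{1/2}\le C\epsilon\,e^{-3t/4}.$$
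Interior elliptic estimates bound $|\eta^\perp(x)|$ by a constant times its
$L^2$-norm on $B(x,1)$. This proves the pointwise estimate.

Now let $N$ be a thickened core. By Lemma~\ref{bounded}, $\eta\in L^2$. If
$\bdry N=\emptyset$, then \eqref{coregap} gives
$\|\eta\|_2\le\frac18\|\eta\|_2$, so $\eta=0$. Otherwise let $\varphi$ be
$e^{\frac34\min(\depth,j)}$, cut off linearly on the compact region
$1\le\depth\le2$. Since $\eta\in L^2$, inequality \eqref{agmon} holds for this
$\varphi$. It bounds $(1-\frac18-\frac34)\|\varphi\eta\|_2$ independently of
$j$. \done

\section{Margulis tubes}\label{tubes}

To construct flat forms we need to solve $d\alpha=\beta$ in a norm that
controls the supremum. The $L^2$ Sobolev norms fail to do so in the thin part.
Corollary~\ref{inverse} permits a weight that repairs this wherever a tube is
collapsed in only one direction. Where it is collapsed in two directions, the
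weight required is exactly the critical one for Proposition~\ref{gap}. On those
regions we will instead use explicit forms whose brackets vanish.

Let $N$ be admissible. Fix $\varepsilon>0$ smaller than the Margulis constant
and smaller than the injectivity radius on a neighborhood of $\Sigma$. By
convexity, the $\varepsilon$-thin part of $M$ lies in the interior of $N$. Put
$$a(x)=\tfrac12\,d(x,M^{\ge\varepsilon}).$$
Each component $\tau$ of the thin part is a tube of some radius $R$, with
metric
$$dr^2+\cosh^2r\,ds^2+\sinh^2r\,d\theta^2.$$
Let $\Delta(r)$ be the intrinsic diameter of the flat torus at radius $r$. This
function is increasing, and $\Delta(r+1)\le e^2\Delta(r)$ for $r\ge1$. If
$R\ge2$ then $\Delta(R)\ge\varepsilon$.

Fix $\Delta_0\le e^{-8}\varepsilon$, which will also be required to be small in
terms of $G$. Call $\tau$ {\em narrow} if $R\ge2$ and $\Delta(2)<\Delta_0$. In
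that case define $r_\tau\in(2,R-4]$ by $\Delta(r_\tau)=\Delta_0$, and set
$$O_\tau=\{r\le r_\tau\},\qquad O_\tau^-=\{r\le r_\tau-1\}.$$
Let $O$ and $O^-$ be the unions of these sets over all narrow tubes. The
constants in this section do not depend on the tube.

\begin{lemma}\label{count}
If $x\in M\setminus O$ has lift $\tilde x$, then at most $Ce^{2a(x)}$ elements
of $\Gamma$ move $\tilde x$ a distance at most $2$.
\end{lemma}

\head{Proof.} Within bounded distance of the thick part this follows by
comparing volumes. Otherwise $x$ is deep in a tube, and the elements in
question lie in the cyclic group of that tube. After moving $x$ a distance at
most $2$, we may assume that it has radius $r\ge2$. Then
$\Delta(r)\ge\Delta_0$. The elements give distinct vectors of bounded length in
the lattice of the torus through $x$. Because the diameter of this torus is
bounded below, those vectors lie on a bounded number of lines parallel to a
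shortest lattice vector. There are thus at most $C/\inj(x)$ of them. Finally,
$\log\sinh\inj$ is $1$-Lipschitz, so $\inj(x)\ge C^{-1}e^{-2a(x)}$. \done

When working in a given tube, we conjugate so that its axis is the axis of $Z$.
Let ${\mathfrak t}\subset\fg$ be the centralizer of $Z$, a Cartan subalgebra.
For $v\in{\mathfrak t}$, the expression $v\,ds$ is a closed $E$-valued 1-form
on the tube. The bracket of two such forms is zero.

The zero weight vector of $V_m$ has non-zero components in the extreme weight
spaces of a translation perpendicular to the axis. Its norm at radius $r$ is
therefore comparable to $e^{mr}$. Writing $v=\sum v_i$ according to
\eqref{kostant}, we obtain
\begin{equation}\label{growth}
|v\,ds|\asymp\sum_i|v_i|\,e^{(m_i-1)r}.
\end{equation}
The covariant derivatives of $v\,ds$ are bounded by constant multiples of the
same expression. So $v\,ds$ is controlled on all of $O_\tau$ by its size near
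$\bdry O_\tau$.

For a form on a region $W$, put
$$|\alpha|_W^2=\int_We^{2a}\sum_{j\le3}|\nabla^j\alpha|^2,$$
where $\nabla$ is the unitary covariant derivative. Let $\cA^1$ be the space of
1-forms on $N$, locally of Sobolev class $H^3$, that equal $v_\tau\,ds$ on each
$O_\tau$ for some $v_\tau\in{\mathfrak t}$, and for which
$$|\alpha|_\cA:=|\alpha|_{N\setminus O^-}$$
is finite. Define $\cA^2$ in the same way, using 2-forms that vanish on $O$.
Both are Hilbert spaces.

\begin{lemma}\label{algebra}
For $\alpha,\alpha'\in\cA^1$ we have $\|\alpha\|\le C|\alpha|_\cA$. Moreover
$[\alpha,\alpha']\in\cA^2$, and
$|[\alpha,\alpha']|_\cA\le C|\alpha|_\cA|\alpha'|_\cA$.
\end{lemma}

\head{Proof.} Let $x\in N\setminus O$. By Lemma~\ref{count}, the ball of radius
$\frac12$ about $\tilde x$ maps to $M$ with multiplicity at most $Ce^{2a(x)}$.
So the $H^3$-norm of the lift of $\alpha$ to this ball is at most
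$C|\alpha|_\cA$. In dimension three, $H^3$ embeds in $C^{1,1/2}$ and is closed
under multiplication. This gives both estimates outside $O$. On $O$ the first
follows from \eqref{growth}, and the bracket vanishes. \done

The next proposition moves a form into $\cA^1$ without changing its exterior
derivative.

\begin{prop}\label{straighten}
Let $\alpha$ be a 1-form on $N$ that is closed on $O$ and has
$|\alpha|_N<\infty$. There is a form $\alpha^\flat\in\cA^1$, depending linearly
on $\alpha$ and equal to $\alpha$ on the thick part, such that
$$d\alpha^\flat=d\alpha\qquad\text{and}\qquad|\alpha^\flat|_\cA\le C|\alpha|_N.$$
\end{prop}

\head{Proof.} Fix a narrow tube, and let $W=\{r_\tau-1\le r\le r_\tau\}$. We
claim that on $W$
\begin{equation}\label{poincare}
\alpha=v\,ds+du,\qquad
\|v\,ds\|_{L^2(W)}+\|u\|_{L^2(W)}\le C\|\alpha\|_{L^2(W)},
\end{equation}
where $v\in{\mathfrak t}$ and $u$ depend linearly on $\alpha$.

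The group $\exp(\cx Z)$ acts on forms on the lifted tube by
$b\cdot\alpha=\Ad(b^{-1})b^*\alpha$. This action commutes with $d$ and
preserves norms. It factors through a compact torus, which acts simply
transitively on each level set $r>0$. Decompose $\alpha=\sum\alpha_\kappa$ into
Fourier modes, where $\kappa$ ranges over the dual lattice of the torus. The
modes are closed and mutually orthogonal. For $X\in\cx Z$, regarded also as a
vector field, Cartan's formula gives
\begin{equation}\label{lie}
d(\alpha_\kappa(X))=(i\kappa(X)+\ad X)\,\alpha_\kappa .
\end{equation}

Suppose $\kappa\ne0$. The torus $r=r_\tau$ has diameter $\Delta_0$, so there is
an $X$ of unit length along it with $|\kappa(X)|\ge\pi/\Delta_0$. At points of
$W$ the operator norm of $\ad X$ is bounded in terms of $G$. If $\Delta_0$ is
small enough, then $i\kappa(X)+\ad X$ has an inverse of norm at most $1$ there.
By \eqref{lie}, the section
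$$u_\kappa=(i\kappa(X)+\ad X)^{-1}\alpha_\kappa(X)$$
satisfies $du_\kappa=\alpha_\kappa$ and $|u_\kappa|\le|\alpha_\kappa|$ on $W$.

Now consider the invariant mode. Put $p=\alpha_0(\partial_s)$ and
$q=\alpha_0(\partial_\theta)$. The fields $\partial_s$ and $\partial_\theta$
correspond to $Z$ and $iZ$, so \eqref{lie} reads
$$dp=[Z,\alpha_0],\qquad dq=i[Z,\alpha_0].$$
Hence $v=p+iq$ is constant. Being invariant, it lies in $\mathfrak t$, and
$|v\,ds|\le2|\alpha_0|$. The $\mathfrak t$-component of $q$ in
$\fg={\mathfrak t}\oplus[Z,\fg]$ is also constant. It vanishes on the axis, so
$q$ takes values in $[Z,\fg]$. On each torus,
$$\alpha_0-v\,ds=-iq\,(ds+i\,d\theta).$$
For a point $h\cdot o$ at radius $r$, the element $\Ad(h^{-1})Z/\cosh r$ lies
in a fixed compact subset of $\fs\setminus\{0\}$. Every non-zero element of
$\fs$ has one-dimensional kernel on $V_m$. So on this compact set $\ad$ has
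constant rank, and its least-norm right inverse is uniformly bounded. It
follows that the least-norm solution of $[Z,w]=-iq$ is an invariant section
with
$$|w|\le C|q|/\cosh r\le C|\alpha_0|.$$
Along each torus $dw=[Z,w](ds+i\,d\theta)=\alpha_0-v\,ds$. Extend $w$ from one
torus to $W$ by integrating the closed form $\alpha_0-v\,ds$ in the radial
direction, and then average over the choice of torus. The result is a primitive
$u_0$ of $\alpha_0-v\,ds$ with
$\|u_0\|_{L^2(W)}\le C\|\alpha_0\|_{L^2(W)}$. Summing over the modes proves
\eqref{poincare}.

Since $du=\alpha-v\,ds$, the $H^4$-norm of $u$ on $W$ is bounded by a constant
times the $H^3$-norm of $\alpha$. Extend $u$ to $r\le r_\tau+1$ by a higher
order reflection in $r$, and cut it off near $r_\tau+1$. Define $\alpha^\flat$
to be $v\,ds$ on $O_\tau$ and $\alpha-du$ on $r_\tau-1\le r\le r_\tau+1$. These
definitions agree on $W$. Do this in every narrow tube, and put
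$\alpha^\flat=\alpha$ elsewhere. The weight $e^{2a}$ varies by a bounded factor
on each collar, so summing over the tubes gives the estimate. \done

\begin{theorem}\label{primitive}
There is a bounded linear map $P$ from the closed forms in $\cA^2$ to $\cA^1$
with $dP\beta=\beta$.
\end{theorem}

\head{Proof.} Since $H^2(\Sigma;E)=0$, Hodge theory on a compact collar of
$\Sigma$ in $N$ gives a primitive $\sigma$ for $\beta$ there, linear in $\beta$
and bounded in $H^4$. Extend $\sigma$ across $\Sigma$ and cut it off. Setting
$\beta=d\sigma$ outside $N$ extends $\beta$ to a closed form on $M$ with
$|\beta|_M\le C|\beta|_\cA$.

Let $\alpha=\cD^{-1}\beta$. By Corollary~\ref{inverse}, $d\alpha=\beta$ and
$\|e^a\alpha\|_2\le2\|e^a\beta\|_2$. Apply the interior elliptic estimate for
$\cD$ on each unit ball in $\hthree$, and integrate it over centers in a
fundamental domain against $e^{2a}$. This gives $|\alpha|_M\le C|\beta|_M$.
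Since $\beta$ vanishes on $O$, we may put $P\beta=(\alpha|_N)^\flat$. \done

\section{Deformation spaces}\label{spaces}

We now solve the flatness equation by a power series, as in the deformation
theory of complex structures \cite{KNS}.

\begin{theorem}\label{existence}
Let $N$ be admissible. There are $r_0,C>0$ and a holomorphic family of flat
forms $\omega(c)$ on $N$, for $c\in L$ with $|c|<r_0$, such that
$\|\omega(c)\|\le C|c|$. The derivative at $0$ of the holonomy $\rho_c$ in the
direction $c$ is a class in $H^1(\Gamma;\fg)$ whose restriction to $\Sigma$ is
$c$.

The constants can be chosen uniformly along a sequence of admissible
submanifolds for which two-sided collars of the boundary converge smoothly.
\end{theorem}

\head{Proof.} The form $h_c$ of Theorem~\ref{lagrangian} satisfies
$|h_c|_N\le C|c|$, by the weighted estimate used in Theorem~\ref{primitive}.
Define
$$\omega_1=h_c^\flat,\qquad
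\omega_l=-\tfrac12P\Big(\sum_{i+j=l}[\omega_i,\omega_j]\Big)\quad(l\ge2).$$
The sum is closed, by induction and the Jacobi identity, so $\omega_l$ is well
defined. It is a homogeneous polynomial of degree $l$ in $c$. By
Lemma~\ref{algebra} and Theorem~\ref{primitive},
$$|\omega_l|_\cA\le C\sum_{i+j=l}|\omega_i|_\cA|\omega_j|_\cA.$$
Comparison with the Catalan numbers gives
$|\omega_l|_\cA\le(4C)^{l-1}|\omega_1|_\cA^l$. So
$\omega(c)=\sum\omega_l$ converges in $\cA^1$ for small $c$. It is flat by
construction, and $\|\omega(c)\|\le C|c|$ by Lemma~\ref{algebra}. The
derivative of the holonomy is the class of $\omega_1$.

The constants depend only on $G$, on $\varepsilon$, and on the extension
operators and Hodge theory in the collar. All of these are uniform along a
convergent sequence of collars, since the dimensions of the cohomology groups
of $\Sigma$ are constant. \done

The representation $\iota|_\Gamma$ is irreducible and has trivial centralizer.
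So the tangent space to the character variety at $[\iota|_\Gamma]$ is
$H^1(\Gamma;\fg)$. The derivative of $c\mapsto[\rho_c]$ is injective, and after
decreasing $r_0$ this map is an embedding.

Next we show that there are no other small deformations.

\begin{theorem}\label{uniqueness}
Let $N$ be a thickened core. If $\omega$ is flat on $N$ and $\|\omega\|$ is
small enough, then $\omega$ is gauge equivalent to $\omega(c)$ for some $c$
with $|c|\le C\|\omega\|$.
\end{theorem}

\head{Proof.} Let $\cH$ be the space of $L^2$ 1-forms $\eta$ on $N$ with
$\cD\eta=0$ and $\eta(\nu)=0$. Restriction to $\Sigma$ maps $\cH$ to $L$, and
we claim it is injective. If $\eta\in\cH$ is exact near $\Sigma$, then
$\eta-du_0$ vanishes near $\Sigma$ for some compactly supported $u_0$. It
extends by zero to a closed $L^2$ form on $M$. By Corollary~\ref{inverse},
$\eta=du$ on $N$ with $u\in L^2$, and integration by parts gives $\eta=0$.

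Let $\Pi$ be the orthogonal projection onto the finite dimensional space $\cH$.
For $C^1$ 1-forms with $\eta,\cD\eta\in L^2$ and $\eta(\nu)=0$ we have
\begin{equation}\label{apriori}
\|\eta\|_2\le C\big(\|\cD\eta\|_2+\|\Pi\eta\|_2\big).
\end{equation}
If not, there are $\eta_j$ of norm $1$ with $\cD\eta_j\to0$ and
$\Pi\eta_j\to0$. By Gaffney's inequality they are bounded in $H^1$ on compact
subsets of $N$. Any weak limit lies in $\cH$ and is orthogonal to $\cH$, so it
is zero. The trace map is compact, so $\eta_j\to0$ in $L^2(\bdry N)$. This
contradicts \eqref{coregap}.

For a small flat form $\omega$, the form $\hat\omega$ of Lemma~\ref{gauge}
satisfies $\cD\hat\omega=-\frac12[\hat\omega,\hat\omega]$. By
Lemma~\ref{bounded} it lies in $L^2$, with $\|\hat\omega\|_2\le C\|\omega\|$.
Define
$$\Psi(c)=\Pi\,\widehat{\omega(c)}.$$
The family $\widehat{\omega(c)}$ is pointwise holomorphic and bounded in $L^2$,
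so $\Psi$ is holomorphic. The derivative of this family at $0$ in the direction
$c$ has the form $h_c^\flat+du$. It lies in $\cH$ and restricts to the class
$c$. Since $\cH$ injects into $L$, the derivative of $\Psi$ at $0$ is an
isomorphism from $L$ to $\cH$.

So for $\|\omega\|$ small there is a $c$ with $|c|\le C\|\omega\|$ and
$\Psi(c)=\Pi\hat\omega$. The difference $\eta=\hat\omega-\widehat{\omega(c)}$
satisfies
$$\Pi\eta=0,\qquad\eta(\nu)=0,\qquad|\cD\eta|\le C\|\omega\|\,|\eta|.$$
By \eqref{apriori}, $\eta=0$. \done

\begin{theorem}\label{dense}
If $\Sigma\ne\emptyset$, then $\rho_c(\Gamma)$ is Zariski dense in $G$ for all
small $c$ outside a proper analytic subset.
\end{theorem}

\head{Proof.} The group $\rho_c(\Gamma)$ is infinite, so the Lie algebra of its
Zariski closure is a non-zero invariant subspace of $\fg$. It therefore
suffices to show that $\Ad\rho_c$ is irreducible. Reducibility is a Zariski
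closed condition, so we need only find one small $c$ for which it fails.

Write $c=\sum c_i$ with $c_i\in L_i$. Each $L_i$ has dimension at least $3$,
and each exponent occurs at most twice. We can thus choose $c$ so that every
$c_i$ is non-zero, and so that $c_i$ and $c_j$ are linearly independent
whenever $i\neq j$ and $V_{m_i}\cong V_{m_j}$. By Schur's lemma, every non-zero
$\PSL_2(\cx)$-equivariant linear map defined on $\fg$ sends $c$ to a non-zero
class. The same is then true of the cocycle $z$ tangent to the path
$t\mapsto\rho_{tc}$.

Suppose that $\Ad\rho_{tc}$ preserves a proper non-zero subspace $F_t$ for a
sequence of non-zero $t\to0$. Passing to a subsequence, $F_t$ converges to a
subspace $F$ invariant under $\Gamma$, and hence under $\PSL_2(\cx)$. Choose an
invariant complement $F'$. Let $q\colon\fg\to\Hom(F,F')$ send $v$ to the
corresponding block of $\ad v$. This map is equivariant, and it is non-zero
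because $F$ is not an ideal.

Write $F_t$ as the graph of $\phi_t\in\Hom(F,F')$, where $\phi_t\to0$. For each
generator $\gamma$, the invariance of $F_t$ gives
$$\phi_t-\gamma\cdot\phi_t=t\,q(z(\gamma))+O(|t|^2+|t||\phi_t|).$$
Dividing by $t$ shows that $q\circ z$ is a limit of coboundaries, and hence is
a coboundary. This contradicts the choice of $c$. \done

\section{Limits}\label{limits}

Uniformly small deformations pass to limits in the following way. Suppose that
discrete faithful representations of $\Gamma$ converge algebraically to the
inclusion. Let $M_j$ be the quotient manifolds, and let $\omega_j$ be flat
forms on convex submanifolds $N_j\subset M_j$ with $\|\omega_j\|\le\epsilon$.
Suppose that every compact subset of the interior of $\tilde N$ lies in
$\tilde N_j$ for large $j$. By the Arzel\`a--Ascoli theorem, a subsequence of
the lifted forms converges locally in $C^1$. The limit is a
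$\Gamma$-equivariant flat form on $\tilde N$ of norm at most $\epsilon$, and
the holonomies converge to its holonomy.

\begin{theorem}\label{density}
Let $N$ be a thickened core. For all small $c$, the representation $\rho_c$ is
a limit of Borel Anosov representations.
\end{theorem}

\head{Proof.} By the density theorem \cite{BB2,NS,Oh}, $\Gamma$ is an algebraic
limit of convex cocompact groups $\Gamma_j$. If $\Omega=\emptyset$ then $c=0$,
and we are done by Corollary~\ref{anosov}. Otherwise the convergence is strong,
because $\Gamma$ has no parabolics \cite{AC}.

Choose a compact core of $M$ whose boundary contains $\Sigma$. For large $j$
the approximating maps carry it to a compact core of $M_j=\hthree/\Gamma_j$,
and they carry $\Sigma$ to a strictly convex surface $\Sigma_j$. Remove from
$M_j$ the ends cut off by $\Sigma_j$, and call the result $N_j$. It is
admissible. Note that $N_j$ retains all the geometrically finite ends that
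approximate degenerate ends of $M$, so it has no boundary other than
$\Sigma_j$. Collars of $\Sigma_j$ converge smoothly to a collar of $\Sigma$.

Theorem~\ref{existence} now gives holomorphic families of $C|c|$-deformations
of $\Gamma_j$ over $N_j$. They are parametrized by balls of a fixed radius in
Lagrangian subspaces $L^j\subset H^1(\Sigma_j;E)$, and $C$ is independent of
$j$. If the radius is small, all of these representations are Borel Anosov by
Corollary~\ref{anosov}.

Identify each $L^j$ isometrically with $\cx^n$, using the $L^2$-norm of
harmonic representatives on $\Sigma_j$. After passing to a subsequence, the
families converge to a holomorphic family $\Phi(c)$ of $C|c|$-deformations of
$\Gamma$ over $N$, with $\Phi(0)=\iota|_\Gamma$. The derivative of $\Phi$ at
$0$, followed by restriction to $\Sigma$, is a limit of linear isometries and
so is injective. By Theorem~\ref{uniqueness}, $\Phi$ maps a neighborhood of $0$
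into the $n$-dimensional manifold $\{[\rho_c]\}$. By the inverse function
theorem its image contains a neighborhood of $[\rho_0]$ in that manifold. \done

\head{Proof of Theorem~\ref{main}.} Theorem~\ref{existence} provides the
family, and Theorem~\ref{lagrangian} gives its dimension. After shrinking the
ball, statement (1) follows from Proposition~\ref{geometry}. Statements (2),
(3) and (4) are Theorems~\ref{uniqueness}, \ref{dense} and~\ref{density}. \done

\head{Proof of Theorem~\ref{surface}.} Here $\Omega/\Gamma$ is a single copy of
$S$, so Theorem~\ref{main} gives a manifold $\cW$ of dimension $(g-1)\dim G$.
It also gives (4) and the Zariski density. Statement (1) was noted after
Proposition~\ref{geometry}.

The degenerate end of $M$ is exited by geodesics of bounded length that
represent simple closed curves converging to $\lambda$. Translation lengths for
$\rho$ are comparable to those for $\Gamma$, which proves (2). By Mj
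\cite{Mj1,Mj2}, there is a continuous equivariant map
$\bdry\pi_1(S)\to\Lambda$ that makes exactly the identifications in (3).
Composing it with the embedding $\xi$ of Proposition~\ref{geometry} completes
the proof. \done

\head{Proof of Theorem~\ref{double}.} The manifolds $Q(\psi^{-j}X,\psi^jY)$
converge algebraically to the infinite cyclic cover $M=\hthree/\Gamma$ of the
mapping torus of $\psi$; see \cite{Th,Mc,BB}. The limit set of $\Gamma$ is the
whole sphere, so the convex hulls of the approximating limit sets exhaust
$\hthree$. By the discussion at the start of this section, every subsequence of
$[\rho_j]$ has a further subsequence converging to an $\epsilon_0$-deformation
over all of $M$. By Theorem~\ref{inflex} that deformation is trivial. Hence
$[\rho_j]\to[\iota\circ\rho_\psi]$. \done

\end{document}
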